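\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Three Bits and a Shared State:\\ Near-Optimal Distributed Testing with Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

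\begin{document}
\maketitle

\begin{abstract}
We consider goodness-of-fit testing when each player holds one sample, sends a constant number of bits to a referee, and shares an entangled state with the other parties in advance. Without entanglement, testing a distribution on $k$ symbols to distance $\eps$ takes $\Theta(k/\eps^2)$ players. Certifying a $d$-dimensional quantum state takes the same number, with $k=d^2$. We show that with entanglement both problems have sample complexity
\[
\widetilde\Theta\bigl(\sqrt k/\eps^2+(k/\eps^2)^{6/7}\bigr)
\]
for every constant message length of at least three bits. This is a polynomial saving already for constant $\eps$. For small $\eps$, three bits per player are as good, up to a constant factor, as handing all the samples to the referee.

Our tests rest on a mechanism by which the referee applies a small rotation, chosen in superposition, to a remote sample of any dimension. The lower bound holds for every shared state, and comes from showing that $n$ entangled players convey Fisher information of trace $\widetilde O(n^{4/3})$. The saving needs multipartite entanglement: if each player is entangled with the referee separately, $\Omega(k/\eps^2)$ players are still required.
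\end{abstract}

\section{Introduction}

When data is spread over many devices and the links are narrow, communication determines how many samples a statistical task needs. The standard model has $n$ players with one sample each, who simultaneously send $\ell$ bits to a referee. Identity testing on $k$ symbols needs $\Theta(\sqrt k/\eps^2)$ samples when the referee sees the data. For constant $\ell$ it needs $\Theta(k/\eps^2)$ players, even with shared randomness~\cite{ACT20a,ACT20b}.

Doosti, Sweke, and Wadhwa~\cite{DSW26} recently extended this model to quantum networks. The samples become copies of a quantum state, and the available resources are bits, qubits, shared randomness, and shared entanglement. They asked how the sample complexity of state certification depends on these resources. The dependence on the first three is now essentially known~\cite{Chen26,CDSW26}, but these bounds all assume that no entanglement is shared. This leaves the following question, which already makes sense for classical data.
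\begin{quote}\it
Can entanglement, distributed before the data arrives, reduce the number of samples needed for testing with short messages? If so, by how much?
\end{quote}
We answer both parts for constant-length messages and an arbitrary shared state. The answer is the same for classical identity testing and for quantum state certification, and we treat the two together.

\subsection{Algorithms and results}

The players hold copies of an unknown $d$-dimensional state $\rho$. The referee must distinguish $\rho=\sigma$ from $\norm{\rho-\sigma}_1>\eps$, where $\sigma$ is known. In the \emph{classical} problem $\rho$ and $\sigma$ are distributions on $d$ symbols, and we set $k=d$. In the \emph{quantum} problem they are density matrices, and we set $k=d^2$. In both cases we write $N=k/\eps^2$.

Our test has the following outline, where $L$ is a parameter.
\begin{algorithm}[H]
\caption{Testing with three bits per player (informal)}
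\begin{algorithmic}[1]
\State Using public coins, choose $L$ random $\pm1$-valued observables.
\State The referee keeps one memory qubit for each observable.
\State Each player measures its sample jointly with its share of the entangled state, and sends one of six outcomes.
\State From these outcomes, the referee rotates each memory qubit by an angle proportional to the empirical mean of its observable.
\State The referee measures the memory, and rejects if the rotations are too large.
\end{algorithmic}
\end{algorithm}

\begin{result}[Testing with shared entanglement]\label{res:ub}
Both problems can be solved with three-bit messages by
$O\bigl(\sqrt k/\eps^2+N^{6/7}\log^{3/7}N\bigr)$ players.
\end{result}

For constant $\eps$, this is $\widetilde O(k^{6/7})$ players for uniformity testing and $\widetilde O(d^{12/7})$ players for state certification. For $\eps\le k^{-5/4}\log^{-3/2}k$ the first term dominates, and the bound equals the optimal rate with no communication constraint. The exponent $6/7$ cannot be improved.

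\begin{result}[Optimality]\label{res:lb}
Let $\sigma$ be maximally mixed and $\ell$ be constant. For every shared state, any $\ell$-bit protocol for either problem needs
$\Omega\bigl(\sqrt k/\eps^2+N^{6/7}/\log^{6/7}N\bigr)$ players.
\end{result}

The state used in Result~\ref{res:ub} entangles many players with one another. Some such structure is necessary.

\begin{result}[Pairwise entanglement]\label{res:pair}
If each player is entangled only with its own register at the referee, then $\Omega(N/2^{\ell/2})$ players are needed.
\end{result}

A qubit can be teleported with two bits, so both lower bounds also cover quantum messages. In the other direction, the referee need not hold any entanglement in advance if the players may send three qubits each. This costs one more logarithmic factor (Corollary~\ref{cor:nodes}). Table~\ref{tab} compares our bounds with earlier ones.

\begin{table}[ht]\centering
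\renewcommand{\arraystretch}{1.45}
\begin{tabular}{|l|c|c|c|}\hline
 & \multicolumn{2}{c|}{\textbf{This work}} & \textbf{Previous}\\\cline{2-4}
 & Arbitrary shared state & Pairwise & No entanglement\\\hline
Identity testing & $\widetilde\Theta\bigl(\frac{\sqrt k}{\eps^2}+\frac{k^{6/7}}{\eps^{12/7}}\bigr)$ & $\Theta\bigl(\frac{k}{\eps^2}\bigr)$ & $\Theta\bigl(\frac{k}{\eps^2}\bigr)$ \cite{ACT20a,ACT20b}\\\hline
State certification & $\widetilde\Theta\bigl(\frac{d}{\eps^2}+\frac{d^{12/7}}{\eps^{12/7}}\bigr)$ & $\Theta\bigl(\frac{d^2}{\eps^2}\bigr)$ & $\Theta\bigl(\frac{d^2}{\eps^2}\bigr)$ \cite{LA24,CDSW26}\\\hline
\end{tabular}
\caption{Number of players for constant $\ell\ge3$, with public coins. The upper bounds in the middle column come from the last one.}\label{tab}
\end{table}

\subsection{Proof techniques}

Suppose that the referee could apply a unitary $U_z$ to every sample, controlled by a register $z$ that it holds in superposition. Then $L$ statistics of the data could be accumulated at once in the phases of this register. We show that three bits per player suffice for this, provided each $U_z$ lies within $1/(16L\log L)$ of the identity in an $L$-dimensional Pauli algebra. The difficulty is that the player's share of the state must depend on $z$, and any record of $z$ left with the player destroys the superposition. We arrange the player's register as a chain of $\log L$ pairs of blocks. Each pair cancels the record left by the previous one, and leaves a record that has been averaged over one more Pauli generator. After the last generator nothing remains. The position in the chain is never transmitted, which is why the message has constant length.

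About $L^3$ players are needed before such weak rotations add up to a visible signal. On the other hand, $L$ random observables detect a far state from $N/\sqrt L$ samples. This is the random hashing argument of~\cite{ACFT19,ACT20b}. Balancing the two costs gives $L\approx N^{2/7}$ and $n\approx N^{6/7}$.

For the lower bound, the usual $\chi^2$ computation is unavailable, since the messages are not independent given $\rho$. We follow the relative entropy through the players one at a time. A classical player whose message distribution moves by $s^2$ in $\chi^2$ divergence adds at most $s^2$ to it. Our main inequality says that an entangled player adds $\widetilde O(s^{4/3})$. We apply this to players who draw their inputs from a common pool of $2n$ samples, for which $s^2\approx1/n$. The referee then learns only $\widetilde O(n^{1/3})$ bits about the pool. This bounds the trace of the Fisher information by $\widetilde O(n^{4/3})$, and a hybrid argument gives $n^{7/3}\gtrsim N^2$ up to logarithms.

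\paragraph{On the scope of the results.} The lower bounds assume that $\eps$ is below an absolute constant. We do not determine the complexity for $\ell\in\{1,2\}$, or its exact dependence on a growing $\ell$. Our referee performs quantum operations, and we make no claim about their circuit size. In~\cite{DSW26} the entanglement consists of Bell pairs between neighboring players. Result~\ref{res:lb} covers every such network, but our protocol uses a more general state.

\subsection{Related prior work}

The centralized sample complexity is $\Theta(\sqrt k/\eps^2)$ both for uniformity testing~\cite{Pan08} and for state certification~\cite{OW15,BOW19}. Under communication constraints, Acharya, Canonne, and Tyagi~\cite{ACT20a,ACT20b} settled classical identity testing. Sequential interaction does not improve their public-coin bound~\cite{ACLST22}, and our hybrid argument follows the pattern of that proof. Barnes, Han, and \"Ozg\"ur~\cite{BHO20} derived lower bounds for distributed estimation from the trace of the Fisher information. Without entanglement this trace is $O(2^\ell n)$.

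The closest work is that of Chen, Doosti, Sweke, and Wadhwa~\cite{CDSW26}, which builds on~\cite{LA24,DSW26,Chen26}. For messages of $n_c$ bits and $n_q$ qubits with $n_c+n_q\le\log d$, they show that public-coin certification without entanglement takes $\Theta(d^2/(2^{n_q+n_c/2}\eps^2))$ players. Result~\ref{res:pair} extends this lower bound to pairwise entanglement, and Result~\ref{res:ub} shows that it fails for general shared states. Entanglement assistance has also been studied for hypothesis testing under a privacy constraint~\cite{JNL26}.

Implementing nonlocal unitaries from entanglement and classical messages is a well-studied task; see~\cite{CDKL01,Ber07} for weak gates and~\cite{YGC10} for gates expanded over a group. We need an exact simulation by a single one-way message whose worst-case length does not depend on the dimension, and we know of no earlier construction with these properties. We specify the referee's operation only through Gram matrices, as is done in quantum state conversion~\cite{LMRSS11}. Our main inequality uses two known devices: optimizing over Kraus representations, from quantum metrology~\cite{FI08,DKG12}, and the resolvent method for the stability of data processing~\cite{CV20}.

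\section{Notation and Preliminaries}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. The operator, trace, and Frobenius norms are $\norm\cdot$, $\norm\cdot_1$, and $\norm\cdot_F$. The normalized trace is $\tau$, and $\norm X_2^2=\tau(X^\dagger X)$. Distributions are identified with diagonal states. Constants hidden in $O(\cdot)$ and $\lesssim$ are absolute, and $d\ge2$, $\eps\in(0,1]$.

\subsection{Protocols with shared entanglement}

Let $M=2^\ell$. Player $i$ receives a register $A_i$ in the state $\rho$. The parties share a finite-dimensional state on $E_1\otimes\dots\otimes E_n\otimes R$. Player $i$ applies a measurement $(W_{i,m})_{m\in[M]}$ to $A_i\otimes E_i$ and sends the outcome. The referee then measures $R$, in a way that depends on the messages, and must answer correctly with probability $2/3$. All of these objects may depend on public coins, but not on $\rho$.

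The entanglement is \emph{pairwise} if, for every value of the coins, $R=R_1\otimes\dots\otimes R_n$ and the shared state is a product of states on the spaces $E_i\otimes R_i$.

\subsection{Pauli coordinates}

Let $d$ be a power of two. Let $g_1,\dots,g_{\log k}$ be the single-qubit operators $Z_j$ in the classical problem, and the operators $Z_j$ and $X_j$ in the quantum problem. For $b\in\mathbb F_2^{\log k}$, let $P_b$ be the Hermitian Pauli string proportional to $\prod_jg_j^{b_j}$. Then $\tau(P_bP_c)=\delta_{bc}$, and
\[
\rho=\frac1d\Bigl(I+\sum_{b\ne0}\theta_bP_b\Bigr),\qquad\theta_b=\tr\rho P_b,\qquad\sum_{b\neq0}\theta_b^2=d\,\norm{\rho-I/d}_F^2 .
\]
Let $B_j$ be the set of $b$ supported on the first $j$ coordinates. The span $\cA_j$ of $\{P_b:b\in B_j\}$ is a $*$-algebra of dimension $2^j$ that acts on at most $j$ qubits.

\subsection{Divergences}

We write $D(\omega\|\xi)$ for the quantum relative entropy in nats. For Hermitian $X$ supported on the support of $\xi$, the Kubo--Mori norm is given by
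\[
\norm X_\xi^2=\int_0^\infty\tr\bigl[X(\xi+u)^{-1}X(\xi+u)^{-1}\bigr]\,du .
\]
It is nonincreasing under channels, and hence $\norm X_\xi^2$ is jointly convex~\cite{Pet96}. In an eigenbasis of $\xi$, the integral equals the sum of $|X_{ij}|^2$ divided by the logarithmic mean of the two eigenvalues. This gives
\begin{equation}\label{eq:km}
\norm X_\xi^2\le\norm{\xi^{-1/4}X\xi^{-1/4}}_F^2,\qquad
\Bigl\lVert\frac1d\sum_bP_b\otimes X_b\Bigr\rVert^2_{(I/d)\otimes\xi}=\sum_b\norm{X_b}_\xi^2 .
\end{equation}
The second identity also holds with $P_b^{\mathsf T}$ in place of $P_b$. We use two further results.

\begin{fact}[\cite{Fre23,HT24}]\label{fact:hs}
Let $\omega,\xi$ be states with $\operatorname{supp}\omega\subseteq\operatorname{supp}\xi$, and let $E_\gamma(\omega\|\xi)=\tr(\omega-\gamma\xi)_+$. Then
\[
D(\omega\|\xi)=\int_1^\infty\Bigl(\frac{E_\gamma(\omega\|\xi)}\gamma+\frac{E_\gamma(\xi\|\omega)}{\gamma^2}\Bigr)d\gamma,\qquad
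\norm{\omega-\xi}_\xi^2=2\int_1^\infty\Bigl(E_\gamma(\omega\|\xi)+\frac{E_\gamma(\xi\|\omega)}{\gamma^3}\Bigr)d\gamma .
\]
\end{fact}
Comparing the integrands, we get for every $B\ge1$
\begin{equation}\label{eq:hs}
D(\omega\|\xi)\le\norm{\omega-\xi}_\xi^2\le2B\,D(\omega\|\xi)+2\int_B^\infty E_\gamma(\omega\|\xi)\,d\gamma .
\end{equation}
For the first inequality, the second integrand is bounded as follows. Since $E_\gamma(\xi\|\omega)$ is nonincreasing in $\gamma$ and $E_1(\xi\|\omega)=E_1(\omega\|\xi)$, one may also argue directly: with $X=\omega-\xi$,
\[
D(\omega\|\xi)=\int_0^1(1-u)\norm X^2_{\xi+uX}\,du\le\norm X_\xi^2 ,
\]
because $\xi+uX\ge(1-u)\xi$ and the norm is nonincreasing in its reference operator. Only the second inequality of~\eqref{eq:hs} uses Fact~\ref{fact:hs}.

\begin{fact}[\cite{HP91,BFT17}]\label{fact:meas}
$\displaystyle D(\omega\|\xi)=\lim_{J\to\infty}\frac1J\sup_{Y>0}\bigl(\tr\omega^{\otimes J}\ln Y-\ln\tr\xi^{\otimes J}Y\bigr)$.
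\end{fact}

\subsection{A reduction to the maximally mixed state}

The next lemma is a version for states of the splitting reductions in~\cite{DK16,Gol16}.

\begin{lemma}\label{lem:red}
For every $\sigma$ there are a power of two $d'\in[2d,4d)$ and a channel $\Lambda$ such that $\Lambda(\sigma)=I/d'$ and $d'\norm{\Lambda(\rho)-I/d'}_F^2\ge\norm{\rho-\sigma}_1^2/16$ for all $\rho$. In the classical problem, $\Lambda$ maps distributions to distributions.
\end{lemma}
\begin{proof}
Work in an eigenbasis of $\sigma$ and put $n_i=\lfloor d\sigma_{ii}\rfloor+1$, so that $\sum_in_i\le2d$. Let $\Lambda_0$ be the channel with Kraus operators $\sum_{i:\,n_i\ge j}n_i^{-1/2}\ket{i,j}\bra i$ for $j\ge1$, with its output embedded in dimension $d'$. Since $\Lambda_0(\sigma)\le I/d$, the map
\[
\Lambda(X)=\frac d{d'}\Lambda_0(X)+\frac{\tr X}{d'}\bigl(I-d\Lambda_0(\sigma)\bigr)
\]
is a channel, and it sends $\sigma$ to $I/d'$. For $X=\rho-\sigma$ and $w_i=n_i/d$,
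\[
d'\norm{\Lambda(X)}_F^2=\frac d{d'}\sum_{i,j}\frac{|X_{ij}|^2}{\max(w_i,w_j)}\ge\frac14\sum_{i,j}\frac{|X_{ij}|^2}{w_i+w_j}.
\]
Every unitary $U$ has $\sum_{i,j}|U_{ij}|^2(w_i+w_j)\le4$. By Cauchy--Schwarz, $\norm X_1^2=\max_U|\tr XU|^2$ is at most four times the last sum.
\end{proof}

\section{A Three-Bit Mechanism for Remote Rotations}

Fix $1\le h\le\log k$ and let $L=2^h$. We first describe a mechanism for a single player.

\begin{theorem}\label{thm:gate}
There are spaces $E\cong R$ of dimension at most $1+4hL$, spaces $G$ and $R'$, and six operators $K_m\colon E\otimes A\to G$ with $\sum_mK_m^\dagger K_m=I$, with the following property. For every unitary $U\in\cA_h$ with $\norm{U-I}\le1/(16hL)$, there are a unit vector $\Psi_U\in E\otimes R$ and isometries $\Upsilon_m^U\colon R\to R'$ such that the operators
\[
C_m^U\colon A\to G\otimes R',\qquad C_m^U\psi=(K_m\otimes\Upsilon_m^U)(\Psi_U\otimes\psi),
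\]
satisfy, for any two such unitaries $U$ and $U'$,
\[
\sum_m(C_m^{U'})^\dagger C_m^U=\tfrac12\bigl(I+U'^\dagger U\bigr).
\]
\end{theorem}

In words, the player performs a fixed measurement and sends $m$, and the referee applies $\Upsilon_m^U$. With probability $1/2$ the net effect is that $U$ acts on the sample. Otherwise the effect does not depend on $U$.

\begin{proof}
Put $\delta=1/(16hL)$. For $0\le j\le h$ define the maps
\[
\cT_j(X)=2^{-j}\sum_{s\in B_j}P_sXP_s,\qquad\cD_j(X)=\cT_j(UXU^\dagger-X).
\]
Let $\Pi_{j,y}=(I+yg_j)/2$ for $j\ge1$ and $y=\pm1$. Since $\cD_j=\frac12(\cD_{j-1}+g_j\cD_{j-1}g_j)$, we have
\begin{equation}\label{eq:chain}
\Pi_{j,y}\,\cD_{j-1}(X)\,\Pi_{j,y}=\Pi_{j,y}\,\cD_j(X)\,\Pi_{j,y}.
\end{equation}
The substitution $s\mapsto s+b$ shows that $\cT_h(P_bX)=\cT_h(XP_b)$ for $b\in B_h$. By linearity, $\cT_h(UXU^\dagger)=\cT_h(XU^\dagger U)$, and so $\cD_h=0$.

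\paragraph{Encoding the maps $\cD_j$.} For $0\le j<h$, let $F_j$ have the orthonormal basis $\{\ket s:s\in B_j\}\cup\{\ket{\bar b}:b\in B_h\}$. Define $Q_j\colon F_j\otimes A\to A$ and a positive operator $\pi_j$ on $F_j$ by
\[
Q_j=\frac1{\sqrt{2^{j+1}}}\sum_{s\in B_j}\bra s\otimes P_s+\frac1{\sqrt{2L}}\sum_{b\in B_h}\bra{\bar b}\otimes P_b,
\qquad
\pi_j=2^{-j}\sum_s\ket s\bra s+\frac1L\sum_b\ket{\bar b}\bra{\bar b}.
\]
Then $Q_jQ_j^\dagger=I$, so $Q_j^\dagger Q_j$ is a projector. Also $\tr\pi_j=2$.

For $Y=\sum_by_bP_b\in\cA_h$, put $\xi(Y)=\sqrt{2L}\sum_by_b\ket{\bar b}$. This vector has norm $\sqrt{2L}\norm Y_2$, and $Q_j(\xi(Y)\otimes\psi)=Y\psi$. Let $\eta_s=\sqrt{2^{j+1}}\ket s$ and $\xi_s=\xi(P_s(U-I))$, and set
\[
\Delta_j=2^{-j}\sum_{s\in B_j}\Bigl((\eta_s+\xi_s)(\eta_s+\xi_s)^\dagger-\eta_s\eta_s^\dagger\Bigr).
\]
Under $Q_j$, the vectors $\eta_s$ and $\eta_s+\xi_s$ act as $P_s$ and $P_sU$. Therefore
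\begin{equation}\label{eq:encode}
Q_j(\Delta_j\otimes X)Q_j^\dagger=\cD_j(X).
\end{equation}
The operator $\Xi=\sum_s\xi_s\bra s$ has norm at most $\sqrt{2L}\,\delta$, because $\norm{(\sum_sc_sP_s)(U-I)}_2\le\delta$ for every unit vector $c$. A direct computation gives
\[
\pi_j^{-1/2}\Delta_j\pi_j^{-1/2}=\sqrt{2L}\,(\Xi+\Xi^\dagger)+2^{-j}L\,\Xi\,\Xi^\dagger .
\]
The right side has norm at most $2L\delta+2L^2\delta^2\le4L\delta$, since $\Xi$ and $\Xi^\dagger$ map between orthogonal subspaces. Hence $\pm\Delta_j\le\pi_j/(4h)$.

\paragraph{The shared state.} Let $E$ be the direct sum of a one-dimensional block $*$ and, for each $0\le j<h$, two copies $(j,+)$ and $(j,-)$ of $F_j$. By the last bound, the block-diagonal operator
\[
\sigma_U=\frac12\ket*\bra*\ \oplus\ \bigoplus_{j,\pm}\Bigl(\frac{\pi_j}{8h}\pm\frac{\Delta_j}2\Bigr)
\]
is a state. We take $\Psi_U$ to be a purification of it.

\paragraph{The measurement.} Each of the following operators is defined on one block of $E\otimes A$, and is zero on all the others.
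\begin{itemize}
\item For $0\le j<h$, $Q_j^+$ is $Q_j$ on the block $(j,+)$. We put $Q_h^+=0$.
\item For $1\le j\le h$, $Q_j^-$ is $Q_{j-1}$ on the block $(j-1,-)$. The operator $Q_0^-$ is the identity of $A$ on the block $*$.
\item For $0\le j<h$, $N_j^\pm$ is $I-Q_j^\dagger Q_j$ on the block $(j,\pm)$, with values in $F_j\otimes A$.
\end{itemize}
Put $\Pi_{0,+1}=I$ and $\Pi_{0,-1}=0$. For $u,y\in\{\pm1\}$ the six Kraus operators are
\[
K_{u,y}=\bigoplus_{j=0}^h\Pi_{j,y}\frac{Q_j^++uQ_j^-}{\sqrt2},\qquad K_u=\bigoplus_{j=0}^{h-1}\frac{N_j^++uN_j^-}{\sqrt2}.
\]
Here the summands map into mutually orthogonal subspaces of $G$. Summing over $u$ cancels the cross terms, so $\sum_mK_m^\dagger K_m=I$.

\paragraph{What the player retains.} Consider the maps $\cN_m^U(X)=K_m(\sigma_U\otimes X)K_m^\dagger$. The state $\sigma_U$ is block diagonal, and each block feeds at most one summand of $K_m$. Thus $\cN_m^U$ is a direct sum over $j$, with no cross terms between blocks. The terms that come from the $\pi_j$ form a completely positive map $\cN_m$ that does not depend on $U$. By~\eqref{eq:encode}, the other terms are as follows.
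\begin{itemize}
\item For $K_u$, the contributions of $+\Delta_j$ and $-\Delta_j$ cancel.
\item For summand $j\ge1$ of $K_{u,y}$, they give $\frac14\Pi_{j,y}(\cD_j(X)-\cD_{j-1}(X))\Pi_{j,y}$, where for $j=h$ we use $\cD_h=0$. This vanishes by~\eqref{eq:chain}.
\item For summand $0$ of $K_{u,+1}$, they give $\frac14X+\frac14\cD_0(X)=\frac14UXU^\dagger$.
\end{itemize}
Let $\iota\colon A\to G$ be the inclusion of summand $0$. We have shown that
\[
\cN_m^U(X)=\cN_m(X)+w_m\,\iota UXU^\dagger\iota^\dagger,
\]
where $w_m=1/4$ for the two outcomes $(u,+1)$, and $w_m=0$ for the rest.

\paragraph{The referee's correction.} Fix Stinespring dilations $C_m\colon A\to G\otimes R'$ of the maps $\cN_m$. Take $R'$ large enough to contain $R$, and to have a unit vector $\ket\perp$ that none of these dilations uses. Then $C_m+\sqrt{w_m}\,\iota U\otimes\ket\perp$ is a dilation of $\cN_m^U$, and so is $\psi\mapsto K_m(\Psi_U\otimes\psi)$. By uniqueness of dilations, some isometry $\Upsilon_m^U$ turns the second into the first. It follows that
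\[
\sum_m(C_m^{U'})^\dagger C_m^U=\sum_mC_m^\dagger C_m+\tfrac12U'^\dagger U .
\]
For $U'=U$ the left side is $I$, so the sum on the right is $I/2$.
\end{proof}

\begin{corollary}\label{cor:mem}
Let $(U_z)_{z\in\cZ}$ be a finite family of unitaries as in Theorem~\ref{thm:gate}. With $n$ players sending three bits each, the referee can obtain the state $\Gamma$ on $\mathbb C^{\cZ}$ given by
\[
\bra z\Gamma\ket{z'}=\frac{\chi(z,z')^n}{|\cZ|},\qquad\chi(z,z')=\frac{1+\tr\rho\,U_{z'}^\dagger U_z}2 .
\]
\end{corollary}
\begin{proof}
The parties share $|\cZ|^{-1/2}\sum_z\ket z\otimes\Psi_{U_z}^{\otimes n}$. The referee holds $z$ and the $n$ copies of $R$. Player $i$ measures $(K_m^\dagger K_m)_m$ and sends the outcome $m_i$. Controlled on $z$, the referee applies $\Upsilon_{m_i}^{U_z}$ to the $i$th copy of $R$. When everything but $z$ is discarded, each player multiplies the $(z,z')$ entry by $\sum_m\tr\rho\,(C_m^{U_{z'}})^\dagger C_m^{U_z}=\chi(z,z')$.
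\end{proof}

\section{Near-Optimal Testing with Shared Entanglement}

We now prove Result~\ref{res:ub}, in the following form.

\begin{theorem}\label{thm:ub}
For every $\sigma$, there is a three-bit protocol that distinguishes $\rho=\sigma$ from $\norm{\rho-\sigma}_1>\eps$ with $O(\sqrt k/\eps^2+N^{6/7}\log^{3/7}N)$ players.
\end{theorem}

Every player first applies the channel of Lemma~\ref{lem:red}. This changes $k$ by a constant factor, so we may assume that $d$ is a power of two and $\sigma=I/d$. Let
\[
\mu^2=\frac1{k-1}\sum_{b\ne0}\theta_b^2 .
\]
Our task is to distinguish $\mu=0$ from $\mu^2=\Omega(1/N)$.

\subsection{Choosing the observables}

Let $V$ be a uniformly random permutation matrix in the classical problem, and a Haar-random unitary in the quantum problem. Conjugating $\rho$ by $V$ leaves $\mu$ unchanged and spreads it over the coordinates. The next lemma is the fourth-moment argument of~\cite{ACFT19} for a random half of the domain. Its analogue for random unitaries is used in~\cite{DSW26}.

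\begin{lemma}\label{lem:hash}
There are constants $c_1>0$ and $C_1\ge1$ such that, for every $h\ge1$, the coordinates of $V\rho V^\dagger$ satisfy the following with probability at least $c_1$. At least $c_1L$ nonzero $b\in B_h$ have $\mu/2\le|\theta_b|\le C_1\mu$, and
\[
r^2:=\sum_{b\in B_h\setminus\{0\}}\theta_b^2\le C_1^2L\mu^2 .
\]
\end{lemma}
\begin{proof}
Assume $\mu>0$ and let $X=\rho-I/d$. The $\theta_b$ with $b\ne0$ are identically distributed, so $\EE\theta_b^2=\mu^2$. We claim that $\EE\theta_b^4\le C_0\mu^4$ for a constant $C_0$.

In the classical problem, $\theta_b$ is the sum of the diagonal entries of $X$ with random balanced signs. Such signs can be generated by matching the symbols at random and choosing an independent sign for each pair. Hence $\EE\theta_b^4\le3(2\norm X_F^2)^2\le12\mu^4$. In the quantum problem, $\theta_b$ has mean zero and is $2\norm X_F$-Lipschitz in $V$ for the Frobenius metric. A $1$-Lipschitz function on $U(d)$ deviates from its mean by $t$ with probability at most $2e^{-\Omega(dt^2)}$~\cite{MM13}. Since $\norm X_F^2/d\le\mu^2$, the claim follows.

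By Paley--Zygmund, $|\theta_b|\ge\mu/2$ with probability at least $p=9/(16C_0)$. Take $C_1^2=8/p$. By Markov's inequality, each of the events $|\theta_b|>C_1\mu$ and $r^2>C_1^2L\mu^2$ has probability at most $p/8$. The fraction of indices in the stated range thus has mean at least $7p/8$, and is at least $p/2$ with probability at least $3p/8$. We may take $c_1=p/4$.
\end{proof}

\subsection{Reading the memory}

Fix a constant $c_2\le1/(128C_1)$ with $1/c_2$ an integer, and set
\[
\lambda=\lambda_L=c_2(hL)^{-3/2},\qquad n_L=\lambda^{-2}=O\bigl((L\log L)^3\bigr).
\]
In this subsection and the next, $b$ and $c$ range over $B_h\setminus\{0\}$ in a fixed order. For $z\in\{\pm1\}^{L-1}$ put
\[
U_z=\prod_be^{i\lambda z_bP_b},\qquad H_z=\sum_bz_bP_b,\qquad\cZ=\bigl\{z:\norm{H_z}\le3\sqrt{hL}\bigr\}.
\]
The $P_b$ act on a space of dimension at most $L$. By the tail bound for matrix Rademacher series~\cite{Tro12}, $\cZ$ omits at most a fraction $2Le^{-9h/2}\le L^{-2}$ of all $z$. Expanding the exponentials gives
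\begin{equation}\label{eq:expand}
\norm{U_z-I-i\lambda H_z}\le(\lambda L)^2 .
\end{equation}
Hence $\norm{U_z-I}\le1/(16hL)$ for $z\in\cZ$, and Corollary~\ref{cor:mem} applies.

Write $z^b$ for $z$ with coordinate $b$ flipped. The operators $\ket z\mapsto-iz_b\ket{z^b}$ are commuting $\pm1$-valued observables. A \emph{run} uses $n_L$ players to prepare $\Gamma$ and then measures all of these observables, giving $Y\in\{\pm1\}^{L-1}$. Let $y=\EE Y$, and let $\Sigma$ be the covariance matrix of $Y$.

\begin{lemma}\label{lem:run}
Suppose that $r\le1/L$. Then $\norm\Sigma_F^2=O(L)$. If $r=0$ then $y=0$. If $|\theta_b|\le\lambda$ then $|y_b|\ge|\theta_b|/(8\lambda)-4\sqrt L\,r$.
\end{lemma}
The proof is a direct computation, given in Appendix~\ref{app:run}.

\subsection{The test}

\begin{algorithm}[H]
\caption{The basic test, with parameters $L$ and $J$}\label{alg:test}
\begin{algorithmic}[1]
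\State Draw $V$ from the public coins. Every player conjugates its input by $V$.
\State Perform $2J$ independent runs. \Comment{$2Jn_L$ players}
\State Let $\bar Y$ and $\bar Y'$ be the averages of the first $J$ and the last $J$ outputs.
\State Reject if $T=\langle\bar Y,\bar Y'\rangle$ exceeds $C_2\sqrt L/J$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:window}
For suitable constants $C_2$ and $C_3$, Algorithm~\ref{alg:test} rejects with probability at most $c_1/4$ if $\mu=0$, and with probability at least $c_1/2$ if
\begin{equation}\label{eq:window}
\frac{C_3\lambda_L^2}{J\sqrt L}\le\mu^2\le\frac{\lambda_L^2}{C_1^2}.
\end{equation}
\end{lemma}
\begin{proof}
Condition on $V$, and write $|y|$ for the Euclidean norm. If $r\le1/L$, then Lemma~\ref{lem:run} gives
\[
\EE T=|y|^2,\qquad\operatorname{Var}T=\frac{\norm\Sigma_F^2}{J^2}+\frac{2y^{\mathsf T}\Sigma y}J\lesssim\frac L{J^2}+\frac{\sqrt L\,|y|^2}J .
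\]
Choose $C_2$ large. By Chebyshev's inequality, the test rejects with probability at most $c_1/4$ when $y=0$, and with probability at least $1/2$ when $|y|^2\ge2C_2\sqrt L/J$.

If $\mu=0$ then $y=0$. Now assume~\eqref{eq:window} and the event of Lemma~\ref{lem:hash}. Then $r\le\lambda\sqrt L\le1/L$. For at least $c_1L$ indices we have $\mu/2\le|\theta_b|\le\lambda$, and for these
\[
|y_b|\ge\frac\mu{16\lambda}-4C_1L\mu\ge\frac\mu{32\lambda},
\]
because $\lambda L\le c_2$. So $|y|^2\ge c_1L\mu^2/(32\lambda)^2$, which is at least $2C_2\sqrt L/J$ if $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
We always have $\mu\le1$. Each player replaces its input by $I/d$ with a suitable constant probability, so that $\mu\le\lambda_2/C_1$. A far state still has $\mu^2\ge c_3/N$ for a constant $c_3>0$.

Let $L_*$ be the largest power of two not exceeding $\min\{k,(N/\log^3N)^{2/7}\}$, or $2$ if that is larger. For $L=2,4,\dots,L_*/2$ we use $J=J_0:=\lceil64C_1^2C_3\rceil$. For $L=L_*$ we use
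\[
J_*=J_0+\Bigl\lceil\frac{C_3\lambda_{L_*}^2N}{c_3\sqrt{L_*}}\Bigr\rceil .
\]
Since $\lambda_L^2\le64\lambda_{2L}^2$, consecutive intervals~\eqref{eq:window} overlap. Together they cover all values of $\mu^2$ from $c_3/N$ to $\lambda_2^2/C_1^2$.

Repeat the test for $L=2^{-j}L_*$ a total of $O(j+1)$ times, and compare the fraction of rejections with $3c_1/8$. By a Chernoff bound, this errs with probability at most $2^{-j}/6$ in either case of Lemma~\ref{lem:window}. We reject if some value of $L$ leads to rejection, so the total error is at most $1/3$. As $n_{L/2}\le n_L/8$, the number of players is
\[
O(J_*n_{L_*})=O\Bigl((L_*\log L_*)^3+\frac N{\sqrt{L_*}}\Bigr)=O\Bigl(N^{6/7}\log^{3/7}N+\frac{\sqrt k}{\eps^2}\Bigr).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:nodes}
Suppose that only the players share entanglement, and that each sends three qubits. Then the bound of Theorem~\ref{thm:ub} holds with an extra factor $O(\log N)$.
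\end{corollary}
\begin{proof}
In one run the referee holds $L-1+n_L\lceil\log(1+4hL)\rceil=O(n_L\log N)$ qubits. Give these to additional players, who ignore their samples and forward them.
\end{proof}

\section{Proofs of Optimality: Lower Bounds for Entangled Protocols}

Throughout this section the reference state is $I/d$, and $\eps$ is below a small constant. We may assume that $d$ is a power of two. Otherwise, let $d_0$ be the largest power of two below $d$. The players can embed a $d_0$-dimensional instance $\rho$ as $(d_0/d)\rho\oplus I/d$, which loses at most a factor $2$ in distance.

Call an $n$-player protocol \emph{noisy} if it has no public coins and each player independently replaces its message by a uniformly random one with probability $\eta=1/(100n)$. We include this noise in the operators $W_{i,m}$ and write
\[
W_{i,m}=I\otimes F_{i,m}+\sum_{b\ne0}P_b\otimes W_{i,m,b},\qquad F_{i,m}\ge\frac\eta MI .
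\]
In the classical problem this form is obtained by dephasing $A_i$. By restricting $E_i$, we may assume that the marginal $\sigma_i$ of the shared state on $E_i$ is invertible.

Let $S_t(\rho)$ be the joint state of the first $t$ messages and of the registers $E_{t+1},\dots,E_n,R$. With $\partial_b=\partial/\partial\theta_b$, the trace of the Fisher information is
\[
\cI_t(\rho)=\sum_{b\ne0}\norm{\partial_bS_t(\rho)}^2_{S_t(\rho)} .
\]

\subsection{From Fisher information to testing}

\begin{lemma}\label{lem:hybrid}
Consider either all protocols or those with pairwise entanglement. Suppose that $n_0$ players suffice for testing. Let $n\ge Cn_0$ for a large constant $C$, and suppose that every noisy $n$-player protocol in the class has $\cI_t(I/d)\le\Phi$ for all $t$. Then $n\Phi=\Omega(N^2)$.
\end{lemma}
\begin{proof}
We first note that $\cI_t(\rho)\le4\Phi$ whenever $\rho\ge I/(2d)$. Indeed, let each player replace its input by the state $2\rho-I/d$ with probability $1/2$. At $I/d$, this new protocol has the state $S_t(\rho)$ and the derivatives $\frac12\partial_bS_t(\rho)$.

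\paragraph{The hard instance.} Let $H=\sum_cv_cP_c$, where $P_c$ runs over the $k'\ge k/4$ basis elements on all qubits but the first. The $v_c$ are independent centered Gaussians of variance $a^2/k'$, with $a=33\eps\le1$. Let $\bar H$ be $H$ with its eigenvalues clipped to $[-1/2,1/2]$, and put
\[
\rho_v=\frac{I+Z\otimes\bar H}d=\frac1d\Bigl(I+\sum_{b\ne0}\theta_b(v)P_b\Bigr)\ge\frac I{2d}.
\]
Clipping is the Euclidean projection onto a convex set, so $v\mapsto\theta(v)$ is $1$-Lipschitz. It is also odd, so $\EE\theta(v)=0$.

We have $\EE\tau(H^2)=a^2$ and $\EE\tau(H^4)\le3a^4$. By Paley--Zygmund, the expected fraction of eigenvalues of modulus at least $a/2$ is at least $3/16$. With probability at least $1/8$ this fraction is at least $1/16$, and then $\norm{\rho_v-I/d}_1=\tau|\bar H|\ge a/32>\eps$.

Repeat the test until its error is at most $1/100$, and add idle players to reach $n$. Its acceptance probabilities on $I/d$ and on a random $\rho_v$ then differ by at least $0.11$. Fix the coins so that this gap is kept, and add the noise, which reduces the gap by at most $0.02$. Writing $\bar S_t=\EE S_t(\rho_v)$, Pinsker's inequality gives $D(\bar S_n\|S_n(I/d))=\Omega(1)$.

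\paragraph{One more player.} By data processing, then~\eqref{eq:hs} and~\eqref{eq:km},
\begin{align*}
D\bigl(\bar S_{t+1}\|S_{t+1}(I/d)\bigr)-D\bigl(\bar S_t\|S_t(I/d)\bigr)
&\le D\bigl(\EE[\rho_v\otimes S_t(\rho_v)]\,\big\|\,(I/d)\otimes\bar S_t\bigr)\\
&\le\sum_{b\ne0}\norm{X_b}^2_{\bar S_t},\qquad X_b=\EE[\theta_b(v)S_t(\rho_v)].
\end{align*}
Let $u$ be uniform on $[0,1]$, and let $v'$ be a copy of $v$ having correlation $u$ with $v$. The Gaussian covariance identity gives
\[
X_b=\frac{a^2}{k'}\,\EE\sum_{b'}G_{bb'}\,(\partial_{b'}S_t)(\rho_{v'}),\qquad G=\nabla\theta(v)\,\nabla\theta(v')^{\mathsf T},
\]
where $\nabla\theta$ is the Jacobian. We have $\norm G\le1$ and $\bar S_t=\EE S_t(\rho_{v'})$. Joint convexity therefore yields
\[
\sum_b\norm{X_b}^2_{\bar S_t}\le\frac{a^4}{k'^2}\,\EE\,\cI_t(\rho_{v'})\lesssim\frac\Phi{N^2}.
\]
Summing over $t<n$ proves the lemma.
\end{proof}

\subsection{Lower bound for pairwise entanglement}

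The message length enters through the following estimate. We drop the index $i$.

\begin{lemma}\label{lem:trace}
Let $\varsigma>0$ act on $E$, with $\tr\varsigma\le1$, and let $\nu_m=\varsigma^{1/2}F_m\varsigma^{1/2}$. Then
\[
\sum_m\sum_{b\ne0}\norm{\nu_m^{-1/4}\varsigma^{1/2}W_{m,b}\,\varsigma^{1/2}\nu_m^{-1/4}}_F^2\le M .
\]
\end{lemma}
\begin{proof}
Fix $m$ and let $e=\varsigma^{1/2}W_m\varsigma^{1/2}$. Then $0\le e\le I\otimes\varsigma$ and $\frac1d\tr_Ae=\nu_m$. The sum over $b$ is at most
\[
\frac1d\tr\bigl(e\,\nu_m^{-1/2}e\,\nu_m^{-1/2}\bigr)\le\frac1d\tr\bigl(e\,\nu_m^{-1/2}\varsigma\,\nu_m^{-1/2}\bigr)=\tr\varsigma\le1 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:pair}
Testing with pairwise entanglement requires $\Omega(N/\sqrt M)$ players.
\end{theorem}
\begin{proof}
Here $S_t(\rho)$ is a product state, so $\cI_t$ is a sum over the first $t$ players. The state of the $i$th message together with $R_i$ is the image, under a fixed channel, of the transpose of
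\[
\bigoplus_m\sigma_i^{1/2}\Bigl(F_{i,m}+\sum_{b\ne0}\theta_bW_{i,m,b}\Bigr)\sigma_i^{1/2}.
\]
By monotonicity, \eqref{eq:km}, and Lemma~\ref{lem:trace}, each player contributes at most $M$ at $I/d$. Apply Lemma~\ref{lem:hybrid} with $\Phi=nM$.
\end{proof}

\subsection{Lower bound for arbitrary entanglement}

Our main inequality compares two measurements on a system that may be entangled with anything else. It is proved in Appendix~\ref{app:step}.

\begin{lemma}\label{lem:step}
Let $(F_m)$ and $(F'_m)$ be $M$-outcome measurements on $E$, with $F_m\ge(\eta/M)I$ and $\eta\in(0,1]$. Let $\omega$ be a state on $E\otimes R$ whose marginal $\sigma_E$ on $E$ is invertible. Put
\[
\varsigma=\frac12\Bigl(\sigma_E+\sum_mF_m\sigma_EF_m\Bigr),\qquad\nu_m=\varsigma^{1/2}F_m\varsigma^{1/2},\qquad\delta_m=\varsigma^{1/2}(F'_m-F_m)\varsigma^{1/2}.
\]
Suppose that $\sum_m\norm{\nu_m^{-1/4}\delta_m\nu_m^{-1/4}}_F^2\le s^2$ for some $s\in(0,1/2]$. Then all positive definite $Y_1,\dots,Y_M$ on $R$ satisfy
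\[
\tr\Bigl[\omega\sum_mF'_m\otimes\ln Y_m\Bigr]\le\tr\Bigl[\omega\ln\sum_mF_m\otimes Y_m\Bigr]+O\Bigl(Ms^{4/3}\ln\frac M{\eta s}\Bigr).
\]
\end{lemma}
Note that $\tr\varsigma\le1$, because $\sum_mF_m^2\le I$.

We apply the lemma to the following experiment. There is a pool of $2n$ input registers, and input $j$ is paired with a reference register $A'_j$ in the state $d^{-2}\sum_bP_b\otimes P_b^{\mathsf T}$. This is a maximally entangled state in the quantum problem, and two copies of a uniform symbol in the classical one. Players $1,\dots,t$ draw their inputs from the pool uniformly without replacement, and the draws are not revealed. Let $S$ denote the registers on which $S_t$ is defined. Their marginal state is $S_t(I/d)$.

\begin{lemma}\label{lem:pool}
For a noisy protocol with $n\ge4M$, we have $I(A'_1\dots A'_{2n}:S)\lesssim M^{5/3}n^{1/3}\ln n$.
\end{lemma}
\begin{proof}
For $0\le i\le t$, let $\omega_i$ be the state of the references, the first $i$ messages, and $E_{i+1},\dots,E_n,R$. Let $\xi=(I/d)^{\otimes2n}\otimes S_t(I/d)$. The mutual information equals $D(\omega_t\|\xi)$.

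Take $Y^{(t)}>0$. We will bound $\tr\omega_t\ln Y^{(t)}-\ln\tr\xi Y^{(t)}$. By operator concavity of the logarithm, we may assume that $Y^{(t)}$ is block diagonal in the messages. For $i=t,\dots,1$, decompose along the $i$th message and define
\[
Y^{(i)}=\sum_m\ket m\bra m\otimes Y^{(i)}_m,\qquad Y^{(i-1)}=\sum_mF_{i,m}\otimes Y_m^{(i)} .
\]
Then $\tr\omega_0\ln Y^{(0)}\le\ln\tr\omega_0Y^{(0)}=\ln\tr\xi Y^{(t)}$.

Fix $i$ and condition on the draws of the earlier players. There are $q>n$ unused inputs. Apply Lemma~\ref{lem:step} to the system formed by these inputs and $E_i$. Its marginal is $(I/d)^{\otimes q}\otimes\sigma_i$, since the earlier players acted on other registers and we do not condition on their messages. Player $i$ performs the measurement
\[
F'_m=I\otimes F_{i,m}+\sum_{b\ne0}\hat\theta_b\otimes W_{i,m,b},\qquad\hat\theta_b=\frac1q\sum_{j\text{ unused}}P_b^{(j)},
\]
which we compare with $F_m=I\otimes F_{i,m}$. We have $\tau(\hat\theta_b\hat\theta_c)=\delta_{bc}/q$. So the sum in the hypothesis of Lemma~\ref{lem:step} is $1/q$ times a sum of the form bounded in Lemma~\ref{lem:trace}, and we can take $s^2=M/n$. Averaging over the earlier draws,
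\[
\tr\omega_i\ln Y^{(i)}\le\tr\omega_{i-1}\ln Y^{(i-1)}+O\bigl(M^{5/3}n^{-2/3}\ln n\bigr).
\]
Adding these inequalities gives $\tr\omega_t\ln Y^{(t)}-\ln\tr\xi Y^{(t)}\lesssim M^{5/3}n^{1/3}\ln n$.

The bound for one step does not depend on the system $R$ of Lemma~\ref{lem:step}. The same recursion therefore applies to $J$ independent copies of the experiment, with $Jt$ steps, and gives $J$ times the bound. We conclude by Fact~\ref{fact:meas}.
\end{proof}

\begin{theorem}\label{thm:fisher}
Every noisy protocol with $n\ge4M$ has $\cI_t(I/d)\lesssim M^{8/3}n^{4/3}\ln^2n$ for all $t$.
\end{theorem}
\begin{proof}
Let $\omega$ be the state of $A'_1$ and $S$ in the pool experiment, and let $\xi=(I/d)\otimes S_t(I/d)$. The references are independent and play symmetric roles. Strong subadditivity and Lemma~\ref{lem:pool} give
\[
D(\omega\|\xi)=I(A_1':S)\le\frac1{2n}I(A'_1\dots A'_{2n}:S)\lesssim M^{5/3}n^{-2/3}\ln n .
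\]
Each player $i\le t$ draws input $1$ with probability $1/(2n)$. Let $\omega^{[i]}$ be the state in that event. All the other inputs are then maximally mixed, so
\[
\omega-\xi=\frac1{2n}\sum_{i\le t}(\omega^{[i]}-\xi)=\frac1{2nd}\sum_{b\ne0}P_b^{\mathsf T}\otimes\partial_bS_t(I/d).
\]
By~\eqref{eq:km}, $\cI_t(I/d)=4n^2\norm{\omega-\xi}_\xi^2$.

It remains to pass from $D$ to this norm, and here the noise helps. Let $\zeta\subseteq[t]$ be the set of players whose message is replaced by noise. Let $\xi_\zeta$ be $\xi$ conditioned on this set, so that $\xi=\EE\xi_\zeta$. Since $W_{i,m}\le I$, we have $\omega^{[i]}\le M\,\EE[\xi_\zeta\mid i\in\zeta]$. As $\Pr[i\in\zeta]=1/(100n)$, it follows that
\[
\omega\le\EE\bigl[(1+50M|\zeta|)\,\xi_\zeta\bigr],\qquad\text{and hence}\qquad E_\gamma(\omega\|\xi)\le\EE\bigl(1+50M|\zeta|-\gamma\bigr)_+ .
\]
Take $B=1+500M\ln n$. Using $x_+^2\le e^x$ and $\EE e^{|\zeta|}\le2$, we obtain
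\[
\int_B^\infty E_\gamma(\omega\|\xi)\,d\gamma\le\tfrac12(50M)^2\,\EE(|\zeta|-10\ln n)_+^2\lesssim M^2n^{-10}.
\]
Now~\eqref{eq:hs} gives $\norm{\omega-\xi}_\xi^2\lesssim M^{8/3}n^{-2/3}\ln^2n$, which proves the theorem.
\end{proof}

Result~\ref{res:lb} is the case of constant $\ell$ of the next theorem.

\begin{theorem}\label{thm:lb}
For every shared state, testing with $\ell$-bit messages requires
\[
\Omega\Bigl(\frac{\sqrt k}{\eps^2}+\frac{N^{6/7}}{2^{3\ell}\log^{6/7}N}\Bigr)\quad\text{players.}
\]
\end{theorem}
\begin{proof}
A referee holding all the samples can simulate any protocol, so the first term follows from~\cite{Pan08,OW15}. Suppose that $n_0$ players suffice, and let $n=\max\{Cn_0,4M\}\lesssim Mn_0$. Lemma~\ref{lem:hybrid} and Theorem~\ref{thm:fisher} give $M^{8/3}n^{7/3}\ln^2n\gtrsim N^2$. Thus $n\gtrsim N^{6/7}/(M^{8/7}\log^{6/7}N)$, and the second term follows.
\end{proof}

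\begin{thebibliography}{ACLST22}\small
\bibitem[ACFT19]{ACFT19} J.~Acharya, C.~L. Canonne, C.~Freitag, and H.~Tyagi. Test without trust: Optimal locally private distribution testing. In \emph{AISTATS}, 2019.
\bibitem[ACLST22]{ACLST22} J.~Acharya, C.~L. Canonne, Y.~Liu, Z.~Sun, and H.~Tyagi. Interactive inference under information constraints. \emph{IEEE Trans. Inf. Theory}, 68, 2022.
\bibitem[ACT20a]{ACT20a} J.~Acharya, C.~L. Canonne, and H.~Tyagi. Inference under information constraints I: Lower bounds from chi-square contraction. \emph{IEEE Trans. Inf. Theory}, 66, 2020.
\bibitem[ACT20b]{ACT20b} J.~Acharya, C.~L. Canonne, and H.~Tyagi. Inference under information constraints II: Communication constraints and shared randomness. \emph{IEEE Trans. Inf. Theory}, 66, 2020.
\bibitem[Ber07]{Ber07} D.~W. Berry. Implementation of multipartite unitary operations with limited resources. \emph{Phys. Rev. A}, 75, 2007.
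\bibitem[BFT17]{BFT17} M.~Berta, O.~Fawzi, and M.~Tomamichel. On variational expressions for quantum relative entropies. \emph{Lett. Math. Phys.}, 107, 2017.
\bibitem[BH\"O20]{BHO20} L.~P. Barnes, Y.~Han, and A.~\"Ozg\"ur. Lower bounds for learning distributions under communication constraints via Fisher information. \emph{J. Mach. Learn. Res.}, 21, 2020.
\bibitem[BOW19]{BOW19} C.~B\u{a}descu, R.~O'Donnell, and J.~Wright. Quantum state certification. In \emph{STOC}, 2019.
\bibitem[CDKL01]{CDKL01} J.~I. Cirac, W.~D\"ur, B.~Kraus, and M.~Lewenstein. Entangling operations and their implementation using a small amount of entanglement. \emph{Phys. Rev. Lett.}, 86, 2001.
\bibitem[CDSW26]{CDSW26} K.~Chen, M.~Doosti, R.~Sweke, and C.~Wadhwa. Distributed quantum property testing with quantum carrier pigeons. arXiv:2609.08864, 2026.
\bibitem[Che26]{Chen26} K.~Chen. Distributed property testing with (quantum) carrier pigeons: Tight bounds on state certification. arXiv:2606.31753, 2026.
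\bibitem[CV20]{CV20} E.~A. Carlen and A.~Vershynina. Recovery map stability for the data processing inequality. \emph{J. Phys. A}, 53, 2020.
\bibitem[DK16]{DK16} I.~Diakonikolas and D.~M. Kane. A new approach for testing properties of discrete distributions. In \emph{FOCS}, 2016.
\bibitem[DKG12]{DKG12} R.~Demkowicz-Dobrza\'nski, J.~Ko{\l}ody\'nski, and M.~Gu\c{t}\u{a}. The elusive Heisenberg limit in quantum-enhanced metrology. \emph{Nat. Commun.}, 3, 2012.
\bibitem[DSW26]{DSW26} M.~Doosti, R.~Sweke, and C.~Wadhwa. Distributed quantum property testing with communication constraints. arXiv:2604.05962, 2026.
\bibitem[FI08]{FI08} A.~Fujiwara and H.~Imai. A fibre bundle over manifolds of quantum channels and its application to quantum statistics. \emph{J. Phys. A}, 41, 2008.
\bibitem[Fre23]{Fre23} P.~E. Frenkel. Integral formula for quantum relative entropy implies data processing inequality. \emph{Quantum}, 7:1102, 2023.
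\bibitem[Gol16]{Gol16} O.~Goldreich. The uniform distribution is complete with respect to testing identity to a fixed distribution. \emph{ECCC}, 2016.
\bibitem[HP91]{HP91} F.~Hiai and D.~Petz. The proper formula for relative entropy and its asymptotics in quantum probability. \emph{Comm. Math. Phys.}, 143, 1991.
\bibitem[HT24]{HT24} C.~Hirche and M.~Tomamichel. Quantum R\'enyi and $f$-divergences from integral representations. \emph{Comm. Math. Phys.}, 405, 2024. arXiv:2306.12343.
\bibitem[JNL26]{JNL26} J.-H. Jung, S.-H. Nam, and S.-H. Lee. Quantum advantage in privacy-preserving hypothesis testing via entanglement-assisted classical communication. arXiv:2611.34029, 2026.
\bibitem[LA24]{LA24} Y.~Liu and J.~Acharya. Quantum state testing with restricted measurements. Preprint, 2024.
\bibitem[LMR$^+$11]{LMRSS11} T.~Lee, R.~Mittal, B.~W. Reichardt, R.~\v{S}palek, and M.~Szegedy. Quantum query complexity of state conversion. In \emph{FOCS}, 2011.
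\bibitem[MM13]{MM13} E.~Meckes and M.~Meckes. Spectral measures of powers of random matrices. \emph{Electron. Commun. Probab.}, 18, 2013.
\bibitem[OW15]{OW15} R.~O'Donnell and J.~Wright. Quantum spectrum testing. In \emph{STOC}, 2015.
\bibitem[Pan08]{Pan08} L.~Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inf. Theory}, 54, 2008.
\bibitem[Pet96]{Pet96} D.~Petz. Monotone metrics on matrix spaces. \emph{Linear Algebra Appl.}, 244, 1996.
\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.
\bibitem[YGC10]{YGC10} L.~Yu, R.~B. Griffiths, and S.~M. Cohen. Efficient implementation of bipartite nonlocal unitary gates using prior entanglement and classical communication. \emph{Phys. Rev. A}, 81, 2010.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:run}}\label{app:run}

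Write $n=n_L=\lambda^{-2}$. For $b\ne c$, Corollary~\ref{cor:mem} gives
\begin{equation}\label{eq:mom}
y_b=\frac1{|\cZ|}\sum_{z,\,z^b\in\cZ}(-iz_b)\chi(z,z^b)^n,\qquad
\EE Y_bY_c=\frac1{|\cZ|}\sum_{z,\,z^{bc}\in\cZ}(-iz_b)(-iz_c)\chi(z,z^{bc})^n .
\end{equation}
We compare these with the values for a single observable. Put
\[
\chi_b(\pm1)=\cos^2\lambda\pm i\theta_b\sin\lambda\cos\lambda,\qquad\tilde y_b=\operatorname{Im}\chi_b(1)^n .
\]
For a uniform sign $z_b$, the mean of $(-iz_b)\chi_b(z_b)^n$ is $\tilde y_b$. All the numbers $\chi$ and $\chi_b$ lie in the unit disc, where $|x^n-x'^n|\le n|x-x'|$. We will also use that
\begin{equation}\label{eq:cs}
|\tr\rho X-\tau(X)|\le r\norm X_2\qquad\text{for all }X\in\cA_h .
\end{equation}

\paragraph{Means.} Let $\Omega$ be the product of the factors of $U_z$ to the right of factor $b$. Then
\[
U_{z^b}^\dagger U_z=\cos2\lambda+iz_b\sin2\lambda\cdot\tilde P_b,\qquad\tilde P_b=\Omega^\dagger P_b\,\Omega .
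\]
As in~\eqref{eq:expand}, $\norm{\Omega-I}_2\le\lambda\sqrt L+(\lambda L)^2\le2\lambda\sqrt L$. So $\norm{\tilde P_b-P_b}_2\le4\lambda\sqrt L$. Both operators are traceless, and~\eqref{eq:cs} gives $|\tr\rho\tilde P_b-\theta_b|\le4\lambda\sqrt L\,r$. Hence $|\chi(z,z^b)-\chi_b(z_b)|\le4\lambda^2\sqrt L\,r$. The range of the first sum in~\eqref{eq:mom} is invariant under flipping $z_b$, so
\begin{equation}\label{eq:mean}
|y_b-p_b\tilde y_b|\le4\sqrt L\,r,\qquad\text{where }\ p_b=\Pr_{z\in\cZ}[z^b\in\cZ]\ge1-2L^{-2}\ge\tfrac12 .
\end{equation}
If $r=0$, this gives $y=0$. Next, $|\chi_b(1)|^n\ge\cos^{2n}\lambda\ge1/3$, and the argument of $\chi_b(1)$ is $\arctan(\theta_b\tan\lambda)$. If $|\theta_b|\le\lambda$, then $n$ times this argument has modulus between $0.99|\theta_b|/\lambda$ and $1.01$. Thus $|\tilde y_b|\ge|\theta_b|/(4\lambda)$, and~\eqref{eq:mean} gives the stated bound on $|y_b|$.

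\paragraph{Covariances.} Flipping the two coordinates one after the other gives
\[
U_{z^{bc}}^\dagger U_z=(\cos2\lambda+iz_c\sin2\lambda\cdot\tilde P_c)(\cos2\lambda+iz_b\sin2\lambda\cdot\tilde P_b),
\]
where $\tilde P_c$ is defined from $z^b$ and obeys the same estimates. By~\eqref{eq:cs} and $\tau(P_cP_b)=0$, we have $|\tr\rho\tilde P_c\tilde P_b|\le8\lambda\sqrt L+r$. Expanding in $\lambda$, both $\chi(z,z^{bc})$ and $\chi_b(z_b)\chi_c(z_c)$ equal
\[
1-2\lambda^2+i\lambda(z_b\theta_b+z_c\theta_c)+O\bigl(\lambda^2\sqrt L\,(r+\lambda)\bigr).
\]
Since $r,\lambda\le1/L$, their $n$th powers differ by $O(L^{-1/2})$. The second sum in~\eqref{eq:mom} omits an $O(L^{-2})$ fraction of all $z$, so $\EE Y_bY_c=\tilde y_b\tilde y_c+O(L^{-1/2})$. By~\eqref{eq:mean} we also have $y_b=\tilde y_b+O(L^{-1/2})$. The off-diagonal entries of $\Sigma$ are therefore $O(L^{-1/2})$, and its diagonal entries are at most $1$. Hence $\norm\Sigma_F^2=O(L)$.\qed

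\section{Proof of Lemma~\ref{lem:step}}\label{app:step}

Let $\Psi$ be a purification of $\omega$, and write $\langle X\rangle=\bra\Psi X\ket\Psi$. Tensor factors equal to the identity are omitted.

\paragraph{Making the $Y_m$ comparable.} Let $\gamma=\eta s^2/M$, and replace each $Y_m$ by $Y_m+\gamma\sum_{m'}Y_{m'}$. This does not decrease the left side of the claimed inequality. Since $F_m\ge(\eta/M)I$, it increases $\sum_mF_m\otimes Y_m$ by at most a factor $1+s^2$, and hence the right side by at most $s^2$. So we may assume that
\[
Y_m\le BY_{m'}\quad\text{for all }m,m',\qquad\text{where }B=1+1/\gamma\ge s^{-2}.
\]
By operator monotonicity, $\Lambda_m=\ln Y_m-\ln Y_1$ has norm at most $\ln B$. Define
\[
V=\sum_m\ket m\otimes F_m^{1/2},\qquad Y=\sum_m\ket m\bra m\otimes Y_m,\qquad\bar Y=V^\dagger YV=\sum_mF_m\otimes Y_m .
\]
The operator $V$ is an isometry. As $\sum_m(F'_m-F_m)=0$, we must bound $\mathsf{gain}-\mathsf{loss}$, where
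\[
\mathsf{gain}=\sum_m\bigl\langle(F'_m-F_m)\otimes\Lambda_m\bigr\rangle,\qquad\mathsf{loss}=\bigl\langle\ln\bar Y-V^\dagger(\ln Y)V\bigr\rangle .
\]
We relate both to the quantity $e=\norm{(I-VV^\dagger)(\ln Y)V\Psi}$.

\paragraph{Bounding $e$ by the loss.} For $t>0$ let
\[
w_t=\bigl(V(\bar Y+t)^{-1}-(Y+t)^{-1}V\bigr)\Psi=(Y+t)^{-1}Y^{1/2}\,X\,\bar Y^{1/2}(\bar Y+t)^{-1}\Psi,
\]
where $X=Y^{1/2}V\bar Y^{-1/2}-Y^{-1/2}V\bar Y^{1/2}$. The first term of $X$ is an isometry. The second has norm at most $B$, because $V^\dagger Y^{-1}V\le BY_1^{-1}\le B^2\bar Y^{-1}$. So $\norm X\le1+B$.

Expanding the square gives $\langle w_t,(Y+t)w_t\rangle=\langle V^\dagger(Y+t)^{-1}V-(\bar Y+t)^{-1}\rangle$. By the integral representation of the logarithm,
\[
\int_0^\infty w_t\,dt=\bigl((\ln Y)V-V\ln\bar Y\bigr)\Psi,\qquad\int_0^\infty\langle w_t,(Y+t)w_t\rangle\,dt=\mathsf{loss}.
\]
In particular $\mathsf{loss}\ge0$ and $e\le\norm{\int w_t\,dt}$.

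Let $\Pi_t$ be the spectral projector of $Y$ onto the eigenvalues $y$ with $t\le(B^6-1)y$. Then
\[
\int_0^\infty\Pi_t(Y+t)^{-1}dt=6\ln B,\qquad\int_0^\infty(I-\Pi_t)Y(Y+t)^{-2}dt=B^{-6},\qquad\int_0^\infty\bar Y(\bar Y+t)^{-2}dt=1,
\]
as multiples of the identity. Pair $\int\Pi_tw_t\,dt$ and $\int(I-\Pi_t)w_t\,dt$ with a unit vector and apply Cauchy--Schwarz to each. This gives
\begin{equation}\label{eq:e}
e\le\sqrt{6\ln B\cdot\mathsf{loss}}+\frac{1+B}{B^3}\le\sqrt{6\ln B\cdot\mathsf{loss}}+2s^4 .
\end{equation}

\paragraph{Bounding the gain by $e$.} Let $g=s^{-2/3}\ge1$, and let $s_m=\norm{\nu_m^{-1/4}\delta_m\nu_m^{-1/4}}_F$. Work in an eigenbasis of $\nu_m$, with eigenvalues $\lambda_i$. Split
\[
\delta_m=\delta_m^{\rm near}+\delta_m^{\rm far}+(\delta_m^{\rm far})^\dagger,
\]
where $\delta_m^{\rm far}$ keeps the entries $(i,j)$ with $\lambda_i>g^2\lambda_j$. On these entries $1/\lambda_i\le g^{-1}/\sqrt{\lambda_i\lambda_j}$. On the entries of $\delta_m^{\rm near}$ we have $1/\lambda_i\le g/\sqrt{\lambda_i\lambda_j}$. Thus $\Theta_m=\frac12\delta_m^{\rm near}+\delta_m^{\rm far}$ satisfies
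\[
\Theta_m+\Theta_m^\dagger=\delta_m,\qquad\norm{\nu_m^{-1/2}\Theta_m}_F^2\le gs_m^2,\qquad\norm{\nu_m^{-1/2}\delta_m^{\rm far}}_F^2\le s_m^2/g .
\]
Let $\kappa=\sum_m\Theta_m$. Since $\sum_m\delta_m=0$, we have $\kappa=\frac12\sum_m(\delta_m^{\rm far}-(\delta_m^{\rm far})^\dagger)$. Using $\sum_m\tr\nu_m\le1$,
\[
\norm\kappa_1\le\sum_m\norm{\nu_m^{1/2}}_F\,\norm{\nu_m^{-1/2}\delta_m^{\rm far}}_F\le s/\sqrt g .
\]
Put $T_m=F_m^{-1}\varsigma^{-1/2}\Theta_m\varsigma^{-1/2}$. Then $F'_m-F_m=F_mT_m+T_m^\dagger F_m$, and $\beta=\sum_mF_mT_m$ equals $\varsigma^{-1/2}\kappa\,\varsigma^{-1/2}$. With $\bar\Lambda=\sum_mF_m\otimes\Lambda_m$, we can write
\[
\mathsf{gain}=2\operatorname{Re}\sum_m\bigl\langle F_m^{1/2}(\Lambda_m-\bar\Lambda)\Psi,\ F_m^{1/2}T_m\Psi\bigr\rangle+2\operatorname{Re}\sum_m\langle F_m\beta\otimes\Lambda_m\rangle .
\]
For the first sum, note that $(I-VV^\dagger)(\ln Y_1)V=0$, so that $\sum_m\norm{F_m^{1/2}(\Lambda_m-\bar\Lambda)\Psi}^2=e^2$. Also $\sigma_E\le2\varsigma$, so
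\[
\sum_m\norm{F_m^{1/2}T_m\Psi}^2\le2\sum_m\tr\bigl(\varsigma T_m^\dagger F_mT_m\bigr)=2\sum_m\norm{\nu_m^{-1/2}\Theta_m}_F^2\le2gs^2 .
\]
For the second sum, we use the standard bound $|\langle X'\otimes\Lambda\rangle|\le\norm\Lambda\,\norm{\sigma_E^{1/2}X'\sigma_E^{1/2}}_1$. We have
\[
\sigma_E^{1/2}F_m\beta\,\sigma_E^{1/2}=\bigl(\sigma_E^{1/2}F_m\varsigma^{-1/2}\bigr)\,\kappa\,\bigl(\varsigma^{-1/2}\sigma_E^{1/2}\bigr),
\]
and both outer factors have norm at most $\sqrt2$ by the definition of $\varsigma$. Altogether,
\begin{equation}\label{eq:gain}
\mathsf{gain}\le2\sqrt{2g}\,s\,e+\frac{4Ms\ln B}{\sqrt g}.
\end{equation}

\paragraph{Conclusion.} Insert~\eqref{eq:e} into~\eqref{eq:gain}, and use $2\sqrt{ax}-x\le a$ with $x=\mathsf{loss}$. We get
\[
\mathsf{gain}-\mathsf{loss}\le12gs^2\ln B+4\sqrt{2g}\,s^5+\frac{4Ms\ln B}{\sqrt g}=O\bigl(Ms^{4/3}\ln B\bigr).
\]
Since $\ln B=O(\ln(M/(\eta s)))$, this proves the lemma.\qed

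\end{document}
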